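# The spinorial τ-invariant takes only two values

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the spinorial τ-invariant of every closed connected spin manifold of dimension $n\ge3$: it is $0$ if $\alpha(M)\neq0$, and otherwise it equals the value of the round sphere. More generally, every closed spin manifold of dimension $n\geq 3$ has a conformal class whose entire conformal Dirac spectrum is as close as we like, in ratio, to that of the round sphere. We also remove the threshold constant from the surgery theorem of Ammann, Dahl and Humbert.

## 1. Introduction

Let $M$ be a closed spin manifold of dimension $n$, with a fixed spin structure. Let $\lambda_k^\pm(g)$ be the $k$-th positive eigenvalue of $\pm D_g$, counted with complex multiplicity. Put

$$\mu_k^\pm(g)=\inf_{\tilde g\in[g]}\lambda_k^\pm(\tilde g)\operatorname{Vol}(M,\tilde g)^{1/n},\qquad s_k=\mu_k^+(S^n,g_{\rm round}),$$

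and $\mu_0^\pm=s_0=0$. It is known that $s_1=\frac n2\omega_n^{1/n}$, where $\omega_n$ is the volume of the unit sphere (see [ADH, §1.2]).

As in [ADH], let $\lambda^\pm_{\min}(M,g)$ be $\mu_1^\pm(g)$ if $D_g$ is invertible, and $0$ otherwise. Set

$$\tau^\pm(M)=\sup_g\lambda^\pm_{\min}(M,g).$$

More generally, $\tau_l^+(M)$ is the supremum over conformal classes of the infimum of the $l$-th *non-negative* eigenvalue at unit volume.

Put $\kappa(M)=\min_g\dim\ker D_g$, and call a metric *minimal* if it attains this minimum. For connected $M$, one has $\kappa(M)=0$ if and only if the index $\alpha(M)\in KO_n$ vanishes [ADH2].

### Previous results

- One always has $\lambda^\pm_{\min}\le s_1$ [A, AGHM]. Martynyuk [M] extended this inequality to higher eigenvalues on locally conformally flat manifolds.
- Ammann and Humbert [AH] proved that $\tau^+$ does not decrease under $0$-dimensional surgery, and computed it for surfaces. They expected $\tau^+$ and $\tau^-$ to differ when $n\equiv3 \bmod 4$.
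- Ammann, Dahl and Humbert [ADH] considered $(M,g)=(M_1,g_1)\sqcup(M_2,g_2)$ with $D_g$ invertible. Let $N$ be obtained by joining $M_1$ and $M_2$ along a closed spin submanifold $W$ of dimension $d\le n-2$ with trivialized normal bundles. They constructed metrics $g_\theta$ on $N$ with
$$\min\{\lambda^+_{\min}(M,g),\Lambda_{n,d}\}\le\liminf_{\theta\to0}\lambda^+_{\min}(N,g_\theta)\le\limsup_{\theta\to0}\lambda^+_{\min}(N,g_\theta)\le\lambda^+_{\min}(M,g),\tag{1}$$
where $\Lambda_{n,d}>0$ is not explicit for $d>0$. They asked whether $0<\tau^+(M)<\min_d\Lambda_{n,d}$ can occur, and proposed studying $\tau_l^+$.
- Ammann and Große [AG] obtained explicit lower bounds for thresholds in codimension at least $3$. For example, simply connected spin $7$-manifolds satisfy $\frac{24}{7}(\tau^+)^2\ge65.2$, while the value for the sphere is about $113.5$. To my knowledge these are the best general lower bounds so far.

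### New results

From now on $n\ge3$.

**Theorem A.** *Let $M$ be a closed spin $n$-manifold. Every metric satisfies $\mu_k^\pm(g)\le s_k$ for all $k$. For every $\delta>0$ there is a minimal metric $g$ such that*

$$\mu_k^+(g)\ge(1-\delta)s_k\quad\text{and}\quad\mu_k^-(g)\ge(1-\delta)s_k\qquad\text{for all }k\ge1 .$$

**Corollary B.** *One has $\tau^+_{\kappa(M)+k}(M)=s_k$ for all $k\ge1$. If $M$ is connected, then*

$$\tau^+(M)=\tau^-(M)=\begin{cases}\frac n2\,\omega_n^{1/n}&\text{if }\alpha(M)=0,\\[2pt] 0&\text{if }\alpha(M)\ne0.\end{cases}$$

This answers the question of [ADH] in the negative, and shows that $\tau^+$ and $\tau^-$ never differ.

In the setting of (1), let $W'\subset M$ be the union of the two copies of $W$. Let $M_r=\{x:\operatorname{dist}(x,W')\ge r\}$. For small $r$, the manifold $N$ is $M_r$ with a neck attached.

**Theorem C (surgery without a threshold).** *In the setting of (1), for all small $r>0$ there is a metric $g_r$ on $N$, equal to $g$ on $M_r$, such that*

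$$\lim_{r\to0}\lambda^+_{\min}(N,g_r)=\lambda^+_{\min}(M,g).$$

*In particular, $\tau^+$ does not decrease under spin surgery of codimension at least $2$.*

We do not compute the constants $\Lambda_{n,d}$. We avoid them by using different metrics on the neck.

### Method

When the volume form is fixed, the Dirac operator is linear in the orthonormal frame, up to a three-form term. If $n\ge3$, a volume-preserving oscillation of the frame of size $\varepsilon$ can therefore average to $\rho D$, with $\rho=\rho(n,\varepsilon)>1$. For conformal factors that do not concentrate, this gains a factor $\rho$. Concentrating factors see almost the Euclidean constants, with an error that depends only on $n$ and $\varepsilon$. On iteration the gains multiply, while the errors do not accumulate.

The construction is motivated by the theorem of Burago and Ivanov [BI] that in dimensions $n\geq 3$ periodic metrics can have a better asymptotic isoperimetric constant than flat space. The oscillations are laminates, as in homogenization theory. We also use Birman–Schwinger counting, IMS localization, and a splitting argument in the spirit of Lions's concentration-compactness principle.

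## 2. Counting eigenvalues

Put $p=\frac{2n}{n+1}$ and $q=\frac{2n}{n-1}$. Unmarked norms and pairings are those of $L^2$, or the corresponding operator norms.

### 2.1 Forms

The *positive index* of a Hermitian form is the supremum of the dimensions of subspaces on which it is positive definite. It is monotone and subadditive in the form. It does not increase under pull-back by a linear map.

By a *form* we mean a bounded Hermitian form $\phi\mapsto A[\phi]$ on $L^p$-spinors, on $M$ or on $\mathbb R^n$. We identify a symmetric operator $A:L^p\to L^q$ with the form $(A\phi,\phi)$. For $0\le V\in L^n$, Hölder's inequality gives

$$\|V^{1/2}u\|_p^2\le\|V\|_n\|u\|^2.\tag{2}$$

Let $\mathcal N(A,V)$ be the positive index of

$$u\mapsto A[V^{1/2}u]-\|u\|^2\qquad\text{on }L^2 .$$

A *weight* is a bounded measurable function $w\ge1$. Define

$$m_k(A,w)=\inf\{\|wV\|_n:\ \mathcal N(A,V)\ge k\},\qquad m_k(A)=m_k(A,1).$$

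By (2), the condition $\mathcal N(A,V)\ge k$ is open in $V$. So we may restrict $V$ to any dense set of non-negative functions. We may also take the test spinors $u$ smooth and compactly supported.

On $(M,g)$ write $D=D_g$, and let $\Pi$ be the orthogonal projection onto $\ker D$. Put

$$L=|D|+\Pi,\qquad J=\operatorname{sign}D,\qquad G=L^{-1/2}JL^{-1/2},$$

where $J=0$ on $\ker D$. Then $D=L^{1/2}JL^{1/2}$. By the Sobolev embedding, $L^{-1/2}:L^p\to L^2$ is bounded. The operators $G$ and $L^{-1}$ are classical pseudodifferential operators of order $-1$, with principal symbols $(\sqrt{-1}\,\xi\cdot)^{-1}$ and $|\xi|^{-1}$ [S]. Let $Q_\lambda$ be the spectral projection of $L$ for $[0,\lambda]$. It has finite rank and a smooth integral kernel.

We also need weighted invariants:

$$\mu_k^\pm(g,w)=\inf\{\lambda_k^\pm(V^2g)\,\|wV\|_n:\ 0<V\in C^\infty(M)\},\qquad \mu_0^\pm(g,w)=0 .$$

Call $A$ a *Green form* of $g$ if $A[D\psi]=(D\psi,\psi)$ for all smooth $\psi$.

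**Lemma 1.** *For every Green form $A$ of $g$ and every $t>0$,*

$$m_k(A,w)\le\mu_k^+(g,w)\le m_k(G-t\Pi,w)+\|w\|_n/t .$$

*Proof.* For smooth $V>0$, let $e(V)$ be the number of eigenvalues of $D_{V^2g}$ in $(0,1)$. By scaling, $\mu_k^+(g,w)=\inf\{\|wV\|_n:e(V)\ge k\}$.

Since $\lambda-\lambda^2>0$ exactly on $(0,1)$, conformal covariance shows that $e(V)$ is the positive index of

$$\psi\mapsto(D\psi,\psi)-\int V^{-1}|D\psi|^2$$

on smooth spinors. This is the pull-back of $A[V^{1/2}u]-\|u\|^2$ under $u=V^{-1/2}D\psi$. Hence $e(V)\le\mathcal N(A,V)$, which gives the first inequality.

For smooth $u$, put $\phi=V^{1/2}u$ and $\psi=G\phi$. Then $D\psi=\phi-\Pi\phi$ and $(D\psi,\psi)=G[\phi]$. The pointwise Cauchy–Schwarz inequality gives

$$\int(V+1/t)^{-1}|D\psi|^2\le\|u\|^2+t\|\Pi\phi\|^2 .$$

Hence $e(V+1/t)\ge\mathcal N(G-t\Pi,V)$, which gives the second inequality. ∎

If $D$ is invertible, it follows that $\mu_k^+(g,w)=m_k(G,w)$. For a given $\phi=V^{1/2}u$, equality holds in (2) when $V$ is a multiple of $|\phi|^{2-p}$. Arguing likewise for $-D$, we recover the formula of [A]:

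$$\lambda_{\min}^\pm(M,g)^{-1}=\sup\{\pm G[\phi]:\|\phi\|_p\le1\}.\tag{3}$$

### 2.2 Euclidean space

On $\mathbb R^n$ let $G_0$ be the inverse of the flat Dirac operator, and let $I_0=(-\Delta)^{-1/2}$. These are forms by the Hardy–Littlewood–Sobolev inequality, and $G_0\le I_0$. We use the Cwikel–Lieb–Rozenblum inequality for $\sqrt{-\Delta}$ [C, D]:

$$\mathcal N(I_0,V)\le C_n\|V\|_n^n.\tag{4}$$

The substitution $x\mapsto-x$ changes $G_0$ into $-G_0$ and preserves $I_0$. So all arguments below apply equally to $-D$. We write them for $D$ and abbreviate $\mu_k=\mu_k^+$.

**Lemma 2.**

(a) *$m_k(G_0)=s_k$, and $\mu_k(g)\le s_k$ for every closed $(M,g)$.*

(b) *$s_{k+l}^n\le s_k^n+s_l^n$. For fixed $l$, we have $s_{k-l}/s_k\to1$ as $k\to\infty$.*

(c) *For $0<\varepsilon<1$ and all $k$, we have $m_k(G_0+\varepsilon I_0)\ge\theta(\varepsilon)s_k$, where*

$$\theta(\varepsilon)^{-n}=(1-\sqrt\varepsilon)^{-n}+C_ns_1^n\varepsilon^{n/2}.$$

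*Proof.* (a) Near any point of $M$ there are coordinates, orthonormal at the origin, in which $dv_g=dx$. To obtain them, replace $x^1$ by $\int_0^{x^1}\sqrt{\det g}\,dx^1$ in normal coordinates. Trivialize the spinor bundle by an orthonormal frame that equals the coordinate frame at the origin. We call this an *adapted chart*.

Suppose $\mathcal N(G_0,V)\ge k$, with $V^{1/2}\in C_c^\infty$ and a $k$-dimensional test space in $C_c^\infty$. In an adapted chart put

$$V_r(x)=r^{-1}V(x/r),\qquad u_r(x)=r^{-n/2}u(x/r).$$

This preserves $\|V\|_n$ and $\|u\|$. Let $\sigma$ be the full local symbol of $G-t\Pi$. Then $r^{-1}\sigma(rx,\xi/r)$ is bounded by $C/|\xi|$, and it tends to the symbol of $G_0$ as $r\to0$. By dominated convergence,

$$(G-t\Pi)[V_r^{1/2}u_r]\to G_0[V^{1/2}u].$$

Thus $m_k(G-t\Pi)\le m_k(G_0)$ for every $t$. Lemma 1 gives $\mu_k(g)\le m_k(G_0)$. In particular $s_k\le m_k(G_0)$.

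For the converse, write the round metric as $f^2dx^2$ in stereographic coordinates. For a smooth spinor $\phi$ on the sphere, put $\phi_0=f^{(n+1)/2}\phi\in L^p(\mathbb R^n)$. The spinor $f^{(n-1)/2}G\phi-G_0\phi_0$ is harmonic and lies in $L^q(\mathbb R^n)$, so it vanishes. Hence $G[\phi]=G_0[\phi_0]$. The norm-preserving substitution $(V,u)\mapsto(fV,f^{n/2}u)$ now gives $m_k(G_0)\le m_k(G)=s_k$.

(b) Take compactly supported potentials and test spaces for $k$ and for $l$, and translate them far apart. The cross terms tend to zero, since the kernel of $G_0$ is $O(|x-y|^{1-n})$. This proves subadditivity. By (4), $s_k^n\ge k/C_n\to\infty$. The limit then follows from $s_k^n-s_l^n\le s_{k-l}^n\le s_k^n$.

(c) Suppose $\mathcal N(G_0+\varepsilon I_0,V)\ge k$. Splitting $\|u\|^2=(1-\sqrt\varepsilon)\|u\|^2+\sqrt\varepsilon\|u\|^2$ gives $k\le k_1+k_2$, where

$$k_1=\mathcal N\big(G_0,V/(1-\sqrt\varepsilon)\big),\qquad k_2=\mathcal N(I_0,\sqrt\varepsilon\,V).$$

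By (a), (b) and (4), $s_k^n\le s_{k_1}^n+k_2s_1^n\le\theta(\varepsilon)^{-n}\|V\|_n^n$. ∎

### 2.3 An almost sharp inequality modulo finite rank

The next lemma is an analogue of Aubin's almost sharp Sobolev inequality. It is essential that $\varepsilon$ does not depend on $(M,g)$.

**Lemma 3.** *For each $\delta\in(0,1)$ there is $\varepsilon=\varepsilon(n,\delta)\in(0,\frac14)$ with the following property. On every closed spin manifold $(M,g)$ there is an operator $F=CQ_\lambda$, with $C,\lambda>0$, such that*

$$A^\sharp:=G+2\varepsilon L^{-1}-F\quad\text{satisfies}\quad m_k(A^\sharp)\ge(1-\delta)s_k\ \text{ for all }k .$$

*Proof.* Choose $\varepsilon$ so that $(1+\varepsilon)^{-1/n}\theta(3\varepsilon)\ge1-\delta$, and put $A_0=G_0+3\varepsilon I_0$.

At the origin of an adapted chart, the principal symbol of $A_0$ exceeds that of $G+2\varepsilon L^{-1}$ by $\varepsilon/|\xi|$. Cover $M$ by adapted charts so small that the difference is positive definite throughout each chart.

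Let $(\chi_\alpha)$ be a finite family of smooth real functions, each supported in one of these charts, with $\sum\chi_\alpha^2=1$. Put $T=\sum\chi_\alpha A_0\chi_\alpha$. Then $T-G-2\varepsilon L^{-1}$ is self-adjoint of order $-1$, with positive definite principal symbol. By Gårding's inequality it is at least $cL^{-1}-C'L^{-2}$ for some $c,C'>0$. Hence $A^\sharp\le T$ once $C$ and $\lambda$ are large enough.

With $V_\alpha=V1_{\{\chi_\alpha\ne0\}}$ we have

$$T[V^{1/2}u]-\|u\|^2=\sum_\alpha\Big(A_0[V_\alpha^{1/2}\chi_\alpha u]-\|\chi_\alpha u\|^2\Big).$$

So $\mathcal N(A^\sharp,V)\le\sum_\alpha\mathcal N(A_0,V_\alpha)$. If $\mathcal N(A^\sharp,V)\ge k$, parts (b) and (c) of Lemma 2 give

$$\theta(3\varepsilon)^ns_k^n\le\int_M\operatorname{mult}\cdot V^n,\qquad\operatorname{mult}(x)=\#\{\alpha:\chi_\alpha(x)\ne0\}.\tag{5}$$

We control the multiplicity by averaging over several partitions. Embed $M$ in some $\mathbb R^{n'}$. Choose an integer $b\ge n'2^{n'}/\varepsilon$, and a real function $\zeta\in C_c^\infty\big((-\frac1{2b},1+\frac1{2b})\big)$ with $\sum_{z\in\mathbb Z}\zeta(\cdot-z)^2=1$. For $l=1,\dots,b$ use the partition

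$$\chi^l_\alpha(x)=\prod_{i=1}^{n'}\zeta(x_i/r-l/b-\alpha_i),\qquad\alpha\in\mathbb Z^{n'} .$$

Here $r$ is so small that the support in $M$ of each function lies in one of the charts. Choose one $F$ that works for all $b$ partitions.

We always have $\operatorname{mult}_l(x)\le2^{n'}$. Moreover $\operatorname{mult}_l(x)=1$ unless some $x_i/r-l/b$ is at distance less than $\frac1{2b}$ from $\mathbb Z$. For given $x$, this happens for at most $n'$ values of $l$. So the average of $\operatorname{mult}_l(x)$ over $l$ is at most $1+\varepsilon$. Averaging (5) over $l$ proves the lemma. ∎

## 3. Oscillating metrics

We identify the spinor bundles of different metrics by the fibrewise isometries of Bourguignon and Gauduchon [BG]. Given $\rho>1$ and an open set $\Omega\subset M$, let $\rho_\Omega$ be the function equal to $\rho$ on $\Omega$ and to $1$ elsewhere.

**Proposition 4.** *For each $\varepsilon\in(0,\frac14)$ there is $\rho=\rho(n,\varepsilon)>1$ with the following property. Let $(M,g)$ be a closed spin manifold and $\Omega\subset M$ an open set. Then there are smooth metrics $g_j$, smooth functions $1\le\rho_j\le\rho$, and bounded self-adjoint operators $K_j$ on $L^2$ such that:*

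1. *$g_j=g$ outside $\Omega$, and $dv_{g_j}=dv_g$;*
2. *$\operatorname{Vol}\{\rho_j\ne\rho_\Omega\}\to0$;*
3. *$\|K_j\|\le\varepsilon$, and $K_j\to0$ strongly;*
4. *on smooth spinors,*
$$D_{g_j}=\rho_j^{1/2}L^{1/2}(J+K_j)L^{1/2}\rho_j^{1/2}.\tag{6}$$

*Proof.* **Step 1: the Dirac operator in a frame.** Let $e_1,\dots,e_n$ be a local oriented orthonormal frame, with $[e_i,e_k]=\sum_lc_{ikl}e_l$. In the associated trivialization, Clifford multiplication by $e_i$ is a constant skew-Hermitian matrix $\gamma_i$, and

$$D=\sum_i\gamma_ie_i+\tfrac14\sum_{i,k,l}g(\nabla_{e_i}e_k,e_l)\gamma_i\gamma_k\gamma_l .$$

In the second sum, the terms with $i=k$ or $i=l$ add up to $\frac12\sum_i(\operatorname{div}e_i)\gamma_i$. Applying Koszul's formula to the remaining terms gives

$$D=\sum_i\gamma_i\mathcal L_{e_i}+\tfrac18\sum_{i,k,l\text{ distinct}}c_{ikl}\gamma_i\gamma_k\gamma_l,\qquad\mathcal L_X=X+\tfrac12\operatorname{div}X.\tag{7}$$

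The operator $\mathcal L_X$ is formally skew-adjoint and depends only on $X$ and the volume form. It satisfies $\mathcal L_{fX}=f\mathcal L_X+\frac12X(f)$. For $f>0$ this equals $f^{1/2}\mathcal L_Xf^{1/2}$.

**Step 2: the profile.** For $a\ge0$ put $Z(a)=\frac1{2\pi}\int_0^{2\pi}e^{a\cos\vartheta}d\vartheta$. This function is strictly increasing, and $Z(0)=1$. Define

$$b_i(a,\vartheta)=\frac1{Z(a)}\exp\Big(a\cos\big(\vartheta+\tfrac{2\pi i}{n-1}\big)\Big)\quad(1\le i\le n-1),\qquad b_n=1,\qquad R(a)=Z(a)^{\frac{n-1}n}.$$

Since $n-1\ge2$, the $n-1$ cosines sum to zero. Therefore

$$\prod_{i=1}^n\big(R(a)\,b_i(a,\vartheta)\big)=1,\qquad\frac1{2\pi}\int_0^{2\pi}b_i(a,\vartheta)\,d\vartheta=1.\tag{8}$$

Choose $a_0=a_0(n,\varepsilon)>0$ such that $\sum_i(b_i-1)^2\le(\varepsilon/4)^2$ for $0\le a\le a_0$ and all $\vartheta$. Set $\rho=R(a_0)>1$.

**Step 3: the metrics.** Fix $j\geq1$, and let $\eta>0$ be a small number to be chosen below.

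Around any point, apply the Gram–Schmidt process to the coordinate fields $\partial_1,\dots,\partial_n$ of oriented normal coordinates, in this order. With $y=x^n$, the resulting frame satisfies

$$e_i(y)=0\qquad\text{for }i<n.\tag{9}$$

The functions $c_{ikl}$ vanish at the centre, so $|c_{ikl}|\le\eta$ on a small ball. Cover $M$ by finitely many such balls $B_1,B_2,\dots$. The open sets

$$U_\alpha=(\Omega\cap B_\alpha)\setminus\bigcup_{\beta<\alpha}\overline{B_\beta}$$

are disjoint and cover $\Omega$ up to a null set. On $U_\alpha$ we use the frame and the coordinate $y$ of $B_\alpha$.

Choose $a\in C_c^\infty(\bigcup U_\alpha)$ with $0\le a\le a_0$ and $\operatorname{Vol}(\Omega\cap\{a\ne a_0\})\le1/j$. Put $\rho_j=R(a)$. This gives property 2.

For $\nu\in\mathbb N$, write $b_i$ for the function $b_i(a(x),\nu y(x))$. Let $g^\nu$ be the metric for which $(\rho_jb_ie_i)_{i=1}^n$ is orthonormal on each $U_\alpha$, and which equals $g$ outside $\operatorname{supp}a$. It is smooth, and by (8) it satisfies property 1. The Bourguignon–Gauduchon map sends the old frame to the new one.

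For distinct $i,k,l$, the structure functions of the new frame are $\rho_j\frac{b_ib_k}{b_l}c_{ikl}$. They contain no derivatives of $\rho_j$ or of the $b_i$. Thus (7) gives

$$D_{g^\nu}=\rho_j^{1/2}(D+P_\nu+H_\nu)\rho_j^{1/2},\tag{10}$$

where

$$P_\nu=\sum_{i<n}\gamma_i\mathcal L_{(b_i-1)e_i},\qquad H_\nu=\tfrac18\sum_{i,k,l\text{ distinct}}\Big(\frac{b_ib_k}{b_l}-1\Big)c_{ikl}\gamma_i\gamma_k\gamma_l .$$

Both operators are symmetric and vanish outside $\operatorname{supp}a$. Moreover $|H_\nu|\le C(n)\eta$. We choose $\eta$ with $C(n)\eta\|L^{-1}\|\le\varepsilon/(2j)$, so that

$$\|L^{-1/2}H_\nu L^{-1/2}\|\le\frac\varepsilon{2j}\qquad\text{for all }\nu.\tag{11}$$

**Step 4: the limit $\nu\to\infty$, with $j$ fixed.** By (9), no derivative falls on the phase $\nu y$:

$$P_\nu=\sum_{i<n}\gamma_i\Big((b_i-1)\mathcal L_{e_i}+\tfrac12e_i(a)\,(\partial_ab_i)(a,\nu y)\Big).$$

So the coefficients of $P_\nu$ are bounded independently of $\nu$. By (8), both $b_i-1$ and $\partial_ab_i$ have mean zero in $\vartheta$. An integration by parts in the coordinate $y$ then shows that

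$$P_\nu\psi\rightharpoonup0\ \text{ weakly in }L^2,\quad\text{for each smooth }\psi.\tag{12}$$

By the choice of $a_0$, we have $\|P_\nu\psi\|\le\frac\varepsilon4\|\nabla\psi\|+C\|\psi\|$, with $C$ independent of $\nu$. The Lichnerowicz formula gives $\|\nabla\psi\|\le\|L\psi\|+C\|\psi\|$. So for some $c>0$ independent of $\nu$,

$$\|P_\nu\psi\|\le\tfrac\varepsilon4\big(\|L\psi\|+c\|\psi\|\big)\le\tfrac{\sqrt2}4\varepsilon\,\|(L+c)\psi\| .$$

Thus $P_\nu(L+c)^{-1}$ and its adjoint $(L+c)^{-1}P_\nu$ have norm at most $\frac{\sqrt2}4\varepsilon$. By the three lines theorem, the same bound holds for

$$\tilde P_\nu=(L+c)^{-1/2}P_\nu(L+c)^{-1/2}.$$

By (12) and the compactness of $(L+c)^{-1/2}$, we have $\tilde P_\nu\psi\to0$ for smooth $\psi$. Hence $\tilde P_\nu\to0$ strongly.

Now $L^{-1/2}P_\nu L^{-1/2}=B\tilde P_\nu B$, where $B=(1+cL^{-1})^{1/2}$. Since $B-1$ is compact, $\|\tilde P_\nu(B-1)\|=\|(B-1)\tilde P_\nu\|\to0$. Therefore $L^{-1/2}P_\nu L^{-1/2}\to0$ strongly, and

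$$\limsup_{\nu\to\infty}\|L^{-1/2}P_\nu L^{-1/2}\|\le\tfrac{\sqrt2}4\varepsilon<\tfrac\varepsilon2 .$$

**Step 5: the diagonal sequence.** Fix an orthonormal basis of $L^2$. Choose $\nu=\nu(j)$ so large that $L^{-1/2}P_\nu L^{-1/2}$ has norm at most $\varepsilon/2$, and maps the first $j$ basis vectors to vectors of norm at most $1/j$. Put

$$g_j=g^\nu,\qquad K_j=L^{-1/2}(P_\nu+H_\nu)L^{-1/2}.$$

Properties 3 and 4 follow from this choice together with (10) and (11). ∎

## 4. The effect on the conformal spectrum

Fix $\delta\in(0,1)$. Take $\varepsilon$ from Lemma 3, and then $\rho$ from Proposition 4. Both depend only on $n$ and $\delta$.

**Proposition 5.** *Let $g$ be minimal, let $\Omega\subset M$ be open, and let $g_j$ be as in Proposition 4. Then each $g_j$ is minimal, and the following hold for both signs.*

(a) *For every $k\ge1$ and every weight $w$,*

$$\liminf_{j\to\infty}\mu_k^\pm(g_j,w)^n\ge\min_{0\le l\le k}\Big\{\mu_l^\pm(g,\rho_\Omega w)^n+(1-\delta)^ns_{k-l}^n\Big\}.$$

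(b) *There are $j_0,k_0$ such that $\mu_k^\pm(g_j)\ge(1-\delta)s_{k-k_0}$ for all $j\ge j_0$ and $k\ge k_0$.*

*Proof.* **Step 1: kernels.** Write $\kappa=\kappa(M)$. On $(\ker D)^\perp$, which has codimension $\kappa$, we have $\|(J+K_j)v\|\ge(1-\varepsilon)\|v\|$. So the spectral subspace of $J+K_j$ for the open interval $(-1+\varepsilon,1-\varepsilon)$ has dimension at most $\kappa$.

On the other hand, by (6) the map $L^{1/2}\rho_j^{1/2}$ injects $\ker D_{g_j}$ into $\ker(J+K_j)$. By definition of $\kappa$, we have $\dim\ker D_{g_j}\ge\kappa$. Hence $g_j$ is minimal, and the spectral subspace above equals $\ker(J+K_j)$ and has dimension $\kappa$.

Let $\Pi_j$ be the orthogonal projection onto this kernel. Then

$$(1-\varepsilon)\|(1-\Pi_j)\Pi\|\le\|(J+K_j)\Pi\|=\|K_j\Pi\|\to0 .$$

Since $\Pi_j$ and $\Pi$ have the same finite rank, $\|\Pi_j-\Pi\|\to0$.

**Step 2: Green forms.** Fix $t>0$, and define $S_j$ and $R_j$ by

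$$S_j=(J+K_j+\Pi_j)^{-1}-(1+t)\Pi_j=J-t\Pi+R_j .$$

The operator $J+\Pi$ is unitary and equal to its inverse. The Neumann series therefore shows that $R_j\to0$ strongly, and that $\limsup\|R_j\|\le\varepsilon/(1-\varepsilon)<2\varepsilon$.

Put $A_j=L^{-1/2}S_jL^{-1/2}$, and let $A^\sharp$ and $F$ be given by Lemma 3 for $g$. For large $j$,

$$A_j\le G+2\varepsilon L^{-1}=A^\sharp+F.\tag{13}$$

Since $(J+K_j)S_j(J+K_j)=J+K_j$, formula (6) shows that $\rho_j^{-1/2}A_j\rho_j^{-1/2}$ is a Green form of $g_j$. The volume forms of $g_j$ and $g$ agree, so Lemma 1 gives

$$\mu_k(g_j,w)\ge m_k(\rho_j^{-1/2}A_j\rho_j^{-1/2},w)=m_k(A_j,\rho_jw).\tag{14}$$

By (13), $\mathcal N(A_j,V)\le\mathcal N(A^\sharp,V)+\operatorname{rank}F$. Together with (14), $\rho_j\geq1$ and Lemma 3, this proves (b) with $k_0=\operatorname{rank}F$.

**Step 3: splitting the potentials.** Fix $k$ and $w$, and put $\ell=\liminf_jm_k(A_j,\rho_jw)$. This is finite by (14) and Lemma 2(a). After passing to a subsequence, choose $V_j$ with

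$$\mathcal N(A_j,V_j)\ge k,\qquad\|\rho_jwV_j\|_n\to\ell .$$

The $V_j$ are bounded in $L^n$. We split them by the standard Kadec–Pełczyński truncation.

Passing to a further subsequence, we may assume that $\int_{\{V_j\le T\}}V_j^n$ converges for every $T\in\mathbb N$. The limits $v(T)$ increase to a finite number $v(\infty)$. Choose $T_j\to\infty$ so slowly that $\int_{\{V_j\le T_j\}}V_j^n\to v(\infty)$. Put

$$E_j=\{V_j>T_j\}\cup\{\rho_j\ne\rho_\Omega\},\qquad V_j'=V_j1_{M\setminus E_j},\qquad V_j''=V_j1_{E_j}.$$

Then $\operatorname{Vol}E_j\to0$, and $\limsup_j\int_{\{V_j'>T\}}(V_j')^n\le v(\infty)-v(T)$.

The operators $X_j=L^{-1/2}(V_j')^{1/2}$ and $Y_j=L^{-1/2}(V_j'')^{1/2}$ are uniformly bounded on $L^2$ by (2). We claim that

$$\lim_{\lambda\to\infty}\limsup_{j\to\infty}\|(1-Q_\lambda)X_j\|=0,\qquad\lim_{j\to\infty}\|Q_\lambda Y_j\|=0\ \text{ for each }\lambda.\tag{15}$$

For the first statement, split $V_j'$ at height $T$ and use (2):

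$$\|(1-Q_\lambda)X_j\|\le(T/\lambda)^{1/2}+C\|V_j'1_{\{V_j'>T\}}\|_n^{1/2}.$$

Now let $j$, then $\lambda$, then $T$ tend to infinity. For the second statement, note that $Q_\lambda L^{-1/2}:L^1\to L^2$ is bounded. Also $\|(V_j'')^{1/2}u\|_1\le\|V_j''\|_1^{1/2}\|u\|$, and $\|V_j''\|_1\to0$ by Hölder's inequality.

**Step 4: decoupling.** For each $\lambda$ we have $\|R_jQ_\lambda\|\to0$, and $Q_\lambda$ commutes with $J-t\Pi$. Inserting $1=Q_\lambda+(1-Q_\lambda)$ to the left of $X_j$ and using (15), we obtain

$$\|R_jX_j\|\to0,\qquad\|Y_j^*(J-t\Pi)X_j\|\to0 .$$

By (15) we also have $F[(V_j'')^{1/2}u]\le o(1)\|u\|^2$, uniformly in $u$.

Expand $A_j[V_j^{1/2}u]=\big(S_j(X_j+Y_j)u,(X_j+Y_j)u\big)$, and apply (13) to the term $(S_jY_ju,Y_ju)$. This gives numbers $\eta_j\to0$ such that, for all $u\in L^2$,

$$A_j[V_j^{1/2}u]\le(G-t\Pi)[(V_j')^{1/2}u]+A^\sharp[(V_j'')^{1/2}u]+\eta_j\|u\|^2 .$$

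Write $\|u\|^2=\|1_{M\setminus E_j}u\|^2+\|1_{E_j}u\|^2$. Subadditivity of the positive index gives

$$k\le\mathcal N\Big(G-t\Pi,\frac{V_j'}{1-\eta_j}\Big)+\mathcal N\Big(A^\sharp,\frac{V_j''}{1-\eta_j}\Big).$$

So for some $l=l(j)\in\{0,\dots,k\}$, the first term is at least $l$ and the second is at least $k-l$. Since $\rho_j=\rho_\Omega$ outside $E_j$ and $\rho_jw\ge1$, Lemma 3 yields

$$\|\rho_jwV_j\|_n^n\ge\|\rho_\Omega wV_j'\|_n^n+\|V_j''\|_n^n\ge(1-\eta_j)^n\Big(m_l(G-t\Pi,\rho_\Omega w)^n+(1-\delta)^ns_{k-l}^n\Big).$$

Let $j\to\infty$. By (14), the original sequence satisfies

$$\liminf_{j\to\infty}\mu_k(g_j,w)^n\ge\ell^n\ge\min_{0\le l\le k}\Big\{m_l(G-t\Pi,\rho_\Omega w)^n+(1-\delta)^ns_{k-l}^n\Big\}.$$

The left side does not depend on $t$. Letting $t\to\infty$ and using Lemma 1 proves (a). ∎

## 5. Proofs of Theorem A and Corollary B

The upper bound in Theorem A is Lemma 2(a). For the lower bound put

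$$\Theta(g)=\inf_{k\ge1}\frac{\min\{\mu_k^+(g),\mu_k^-(g)\}}{s_k},\qquad\Theta^*=\sup_{g\text{ minimal}}\Theta(g)\le1 .$$

Fix $\delta$, $\varepsilon$ and $\rho$ as in Section 4.

We first check that $\Theta(g)>0$. By Lemma 1 and (2), $\mu_k(g)\ge m_k(G)\ge m_1(G)>0$. Since $G\le A^\sharp+F$, we also have $m_k(G)\ge(1-\delta)s_{k-k_0}$ for $k\geq k_0=\operatorname{rank}F$. The same holds for $-D$. Lemma 2(b) now gives $\Theta(g)>0$.

Let $g$ be minimal, and apply Proposition 5 with $\Omega=M$ and $w=1$. Then $\mu_l^\pm(g,\rho_\Omega)=\rho\,\mu_l^\pm(g)\ge\rho\,\Theta(g)s_l$. Since $s_l^n+s_{k-l}^n\ge s_k^n$, part (a) gives, for each fixed $k$,

$$\liminf_{j\to\infty}\mu_k^\pm(g_j)\ge\min\{\rho\,\Theta(g),\,1-\delta\}\,s_k .$$

Part (b) controls all large $k$ uniformly in $j\ge j_0$, because $s_{k-k_0}/s_k\to1$. Therefore

$$\liminf_{j\to\infty}\Theta(g_j)\ge\min\{\rho\,\Theta(g),\,1-\delta\}.$$

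The $g_j$ are minimal, and $\rho$ does not depend on $g$. Taking the supremum over $g$ gives

$$\Theta^*\ge\min\{\rho\,\Theta^*,\,1-\delta\}.$$

Since $\rho>1$ and $0<\Theta^*<\infty$, this forces $\Theta^*\ge1-\delta$. As $\delta$ was arbitrary, $\Theta^*=1$. This proves Theorem A. ∎

For any metric, the $(\kappa(M)+k)$-th non-negative eigenvalue is at most $\lambda_k^+$, with equality for minimal metrics. Minimality is conformally invariant. So Theorem A gives $\tau^+_{\kappa(M)+k}(M)=s_k$. Likewise, $\tau^\pm(M)=s_1$ if $\kappa(M)=0$, and $\tau^\pm(M)=0$ otherwise. For connected $M$, the condition $\kappa(M)=0$ is equivalent to $\alpha(M)=0$ [ADH2]. This proves Corollary B. ∎

## 6. Proof of Theorem C

We first show that the oscillations can be confined to an open set. Write $G_h$ for the operator $G$ of a metric $h$.

**Lemma 6.** *Let $(N,h)$ be a closed spin manifold with $D_h$ invertible, and let $\Omega\subset N$ be open. Put*

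$$\beta(h,\Omega)=\sup\{G_h[\phi]:\ \|\phi\|_p\le1,\ \phi=0\text{ on }\Omega\}.$$

*Then*

$$\sup\{\lambda^+_{\min}(N,h'):\ h'=h\text{ outside }\Omega\}\ge\min\{\beta(h,\Omega)^{-1},s_1\}.$$

*Proof.* Fix $\delta$ and $\rho$ as in Section 4. Let $\mathcal S(w)$ be the supremum of $\mu_1(h',w)$ over all metrics $h'$ that have invertible Dirac operator and equal $h$ outside $\Omega$. Proposition 5(a) with $k=1$ gives

$$\mathcal S(w)\ge\min\{\mathcal S(\rho_\Omega w),(1-\delta)s_1\}.$$

By induction, $\mathcal S(1)\ge\min\{\mu_1(h,\rho_\Omega^{\,l}),(1-\delta)s_1\}$ for every $l\in\mathbb N$.

Suppose $\mathcal N(G_h,V)\ge1$, and put $x=\|\rho_\Omega^{\,l}V\|_n$. There is $\phi=V^{1/2}u$ with $\|u\|=1$ and $G_h[\phi]>1$. By (2),

$$\|1_{N\setminus\Omega}\phi\|_p^2\le x,\qquad\|1_\Omega\phi\|_p^2\le\rho^{-l}x .$$

Hence $1<\big(\beta(h,\Omega)+C\rho^{-l/2}\big)x$, where $C$ depends only on $h$. By Lemma 1,

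$$\mu_1(h,\rho_\Omega^{\,l})\ge\big(\beta(h,\Omega)+C\rho^{-l/2}\big)^{-1}.$$

Let $l\to\infty$, and then $\delta\to0$. ∎

Now take $M$, $g$, $W'$ and $N$ as in Theorem C, and put $\lambda=\lambda^+_{\min}(M,g)\le s_1$.

**Starting metrics.** The metrics in (1) are constructed in [ADH, §§3.4 and 4.1]. They are conformal to $g$ outside an arbitrarily small neighbourhood of $W'$, and their construction does not depend on the orientation. Apply [ADH, Theorems 1.1 and 1.2] to them with both orientations, and then change the conformal factor. This gives radii $r_i\to0$ and metrics $h_i$ on $N$ such that

$$h_i=g\ \text{ on }M_{r_i},\qquad\inf_i\lambda^\pm_{\min}(N,h_i)>0 .$$

By (3) and polarization, the operators $G_{h_i}:L^p\to L^q$ are uniformly bounded.

**Cut-off functions.** Let $0\le\chi_r\le1$ be smooth, supported in the interior of $M_r$, equal to $1$ on $M_{2r}$, and such that $|d\chi_r|\le2/r$. Since $p<2\le n-d$,

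$$\|d\chi_r\|_p^p\le Cr^{\,n-d-p}\to0\qquad\text{as }r\to0.\tag{16}$$

**Lower bound.** Fix a small $r>0$, and put $\Omega=N\setminus M_r$. We claim that

$$\limsup_{i\to\infty}\beta(h_i,\Omega)\le1/\lambda.\tag{17}$$

Let $\phi_i$ be supported in $M_r$, with $\|\phi_i\|_p\le1$. For large $i$, the spinors $\psi_i=G_{h_i}\phi_i-G_g\phi_i$ are harmonic in the interior of $M_{r_i}$ and uniformly bounded in $L^q(M_{r_i})$. By interior elliptic estimates, every subsequence has a further subsequence that converges locally smoothly on $M\setminus W'$ to a harmonic spinor $\psi\in L^q(M)$.

Test the equation $D_g\psi=0$ against $\chi_{r'}\varphi$, with $\varphi$ smooth on $M$, and let $r'\to0$. By (16), $\psi$ is weakly harmonic on all of $M$. Since $D_g$ is invertible, $\psi=0$. Hence $\psi_i\to0$ uniformly on $M_r$. By (3),

$$G_{h_i}[\phi_i]=G_g[\phi_i]+o(1)\le1/\lambda+o(1).$$

This proves (17).

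Apply Lemma 6 to $h_i$ for large $i$. We obtain a metric $g_r$ on $N$, equal to $g$ on $M_r$, with $\lambda^+_{\min}(N,g_r)\ge\lambda-r$.

**Upper bound.** Let $\psi$ be a smooth spinor on $M$ with $(D_g\psi,\psi)>0$. We can regard $\chi_r\psi$ as a spinor on $(N,g_r)$. By (3) and (16), as $r\to0$,

$$\lambda^+_{\min}(N,g_r)\le\frac{\|D_g(\chi_r\psi)\|_p^2}{(D_g(\chi_r\psi),\chi_r\psi)}\longrightarrow\frac{\|D_g\psi\|_p^2}{(D_g\psi,\psi)} .$$

By (3), the infimum of the last quotient over $\psi$ is $\lambda$. Hence $\lambda^+_{\min}(N,g_r)\to\lambda$.

Taking the supremum over $g$ gives $\tau^+(N)\ge\min\{\tau^+(M_1),\tau^+(M_2)\}$. Surgery is the case $M_2=S^n$, $W=S^d$, and there $\tau^+(M_2)=s_1\ge\tau^+(M_1)$. This proves Theorem C. ∎
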